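\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand\E{\mathbb{E}}
\newcommand\Z{\mathbb{Z}}
\newcommand\R{\mathbb{R}}
\newcommand\Q{\mathbb{Q}}
\newcommand\B{\mathcal{B}}
\newcommand\CC{\mathcal{C}}
\newcommand\I{\mathcal{I}}
\newcommand\eps{\varepsilon}
\newcommand\den{\operatorname{den}}

\title[Quasipolynomial bounds for nonlinear progressions]{Quasipolynomial Bounds for Nonlinear Progressions and a Local-to-Global Principle for the Polynomial Szemer\'edi Theorem}
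\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a subset of $\{1,\dots,N\}$ with no non-trivial progression $x, x+a_1y^{d_1},\dots,x+a_my^{d_m}$, where the exponents are distinct, has density $O(\exp(-(\log N)^c))$. For an arbitrary jointly intersective family of polynomials of distinct degrees we save any power of $\log N$. Earlier bounds saved a small power of $\log N$, even for $x,x+y,x+y^2$. It follows that every set of positive integers with divergent reciprocal sum contains all of these progressions; in particular the primes contain them for reasons of density alone. Both bounds come from a local-to-global principle, which transfers the problem to the integers modulo a power of one squarefree number.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Concatenation of almost invariance}

Let $B$ be a subset of a finite abelian group that is invariant under a shift $h_1$, and also under a shift $h_2$. Then every $x \in B$ begins a configuration $x,x+h_1,x+h_2$ in $B$. This trivial remark is quite robust. One may use one average of $1_B$ for the first shift and an unrelated average for the second, and one may allow errors that are a fixed fraction of the density of $B$. In the following statement, $F_i'$ plays the role of a translate of $F_i$.

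\begin{proposition}[Overlap of averages]\label{overlap}
Let $B$ have measure $\beta>0$ in a finite probability space. For $1 \le i \le m$ let $\B_i$ be a partition, let $F_i \coloneqq \E(1_B|\B_i)$, and let $F_i'$ be a real $\B_i$-measurable function with $\|F_i-F_i'\|_1 \le \beta/(8m)$. Then the set of $x \in B$ such that $F_i'(x) \ge \beta/(8m)$ for all $i$ has measure at least $\beta/2$.
\end{proposition}

\begin{proof}
If $U$ is $\B_i$-measurable, then $B \cap U$ has measure $\E F_i1_U$. This is at most $\beta/(4m)$ for $U = \{F_i < \beta/(4m)\}$, and at most $2\|F_i-F_i'\|_1 \le \beta/(4m)$ for $U=\{F_i'<F_i/2\}$. Remove these $2m$ sets from $B$.
\end{proof}

Accuracy of this relative kind is cheap to arrange.

\begin{proposition}[Choice of scale]\label{scale}
Let $B,\beta$ be as above. For $1 \le i \le m$ let $\B_{i,0},\dots,\B_{i,n}$ be an increasing or decreasing chain of partitions, and put $F_{i,k} \coloneqq \E(1_B|\B_{i,k})$. Then there is $k<n$ such that, for all $i$,
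$$ \|F_{i,k+1}-F_{i,k}\|_1 \le \beta \Big(\frac{2m\log(1/\beta)}{n}\Big)^{1/2}. $$
\end{proposition}

\begin{proof}
The quantity $\E F_{i,k}\log F_{i,k}$ lies in $[\beta\log\beta,0]$. If $F \ge 0$ has mean $\beta$ and $F'$ is a conditional expectation of $F$, Pinsker's inequality gives
$$ \E F\log F-\E F'\log F' = \E F\log(F/F') \ge \|F-F'\|_1^2/(2\beta).$$
Hence $\sum_{i,k}\|F_{i,k+1}-F_{i,k}\|_1^2 \le 2m\beta^2\log(1/\beta)$, and we pigeonhole in $k$.
\end{proof}

Pigeonholing over scales was used by Bourgain \cite{bourgain} to find the pattern $x,x+y,x+y^2$ in subsets of the real line. With entropy in place of the $L^2$ norm, the number of scales needed is only logarithmic in $1/\beta$. In the integers there is a further obstacle. The number of patterns depends on the distribution of the set to every modulus up to a power of $1/\beta$, and the least common multiple of these moduli is exponentially large. The purpose of this paper is to remove that obstacle.

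\subsection{Sets without polynomial progressions}

\begin{definition}[Progressions]\label{prog-def}
Throughout the paper, $P=(P_1,\dots,P_m)$ is a family of polynomials in $\Z[y]$ of degrees $1 \le d_1<\dots<d_m=d$, and $P_0 \coloneqq 0$. A \emph{non-trivial progression} is a tuple $(x+P_i(y))_{0 \le i \le m}$ of distinct integers, with $x \in \Z$ and $y$ a positive integer. We write $r_P(N)$ for the largest size of a subset of $[N] \coloneqq \{1,\dots,N\}$ containing no non-trivial progression. The family is \emph{jointly intersective} if $P_1,\dots,P_m$ have a common root to every modulus.
\end{definition}

Bergelson and Leibman \cite{bl} proved that $r_P(N)=o(N)$ when all the $P_i$ vanish at the origin. Bergelson, Leibman and Lesigne \cite{bll} extended this to jointly intersective families, which are the only ones for which it can hold. These theorems need no hypothesis on the degrees, but they give no rate of decay.

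Rates became available through the concatenation theorems of Tao and Ziegler \cite{tz-concat}, which convert averages of local Gowers norms into global ones and were designed for the study of polynomial progressions in sparse sets such as the primes. Using a quantitative form of concatenation, Peluse and Prendiville \cite{pp} showed that $r_{(y,y^2)}(N) \ll N(\log\log N)^{-c}$, and Peluse \cite{peluse} obtained the same shape of bound for all families of distinct degrees vanishing at the origin. These bounds were improved to $N(\log N)^{-c}$, for a small $c>0$, by Peluse and Prendiville \cite{pp-log} and by Shao and Wang \cite{sw} respectively. More recent work treats higher dimensions \cite{gmz,hs} and shifted prime values of $y$ \cite{kmtt}. As far as we know, a small power of $\log N$ has remained the best saving for families with $m \ge 2$.

Our main results are as follows.

\begin{theorem}[Quasipolynomial bound for monomials]\label{main-mono}
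Let $P_i(y)=a_iy^{d_i}$, where the $a_i$ are non-zero integers and $1 \le d_1<\dots<d_m$. Then there is $c=c(P)>0$ such that
$$ r_P(N) \ll_P N\exp\big(-(\log N)^c\big). $$
\end{theorem}

\begin{theorem}[Arbitrary logarithmic saving]\label{main-gen}
Let $P$ be a jointly intersective family of distinct degrees. Then for every $s>0$ and $N \ge 2$,
$$ r_P(N) \ll_{P,s} N(\log N)^{-s}. $$
\end{theorem}

Theorem \ref{main-mono} covers the nonlinear Roth configuration $x,x+y,x+y^2$, and more generally $x,x+y,\dots,x+y^m$ for every $m$. The case $m=1$ has its own literature, with sharper results; for square differences Green and Sawhney \cite{gs} obtained the saving $\exp(-c\sqrt{\log N})$. Their use of hypercontractivity is the model for Section \ref{spread-sec} below. For arithmetic progressions, a bound of the shape in Theorem \ref{main-mono} is due to Kelley and Meka \cite{km} for length three, and has been announced for all lengths in \cite{openai}. We do not use these results.

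The next example explains why general families are harder than monomials.

\begin{example}\label{ap-ex}
Let $m \ge 2$, $P_1=y$, and $P_i=iy+y^i$ for $2 \le i \le m$. Let $N=2^{2^n}$, and let $\rho$ be the largest density of a subset of $[N]$ with no $(m+1)$-term arithmetic progression. For $J=1,2,4,\dots,2^{n-1}$, choose $S_J \subset [0,2^{J-1})$ of size at least $\rho 2^{J-1}$ with no such progression. Let $A$ consist of the even $x \in [0,N)$ whose block of binary digits in positions $[J,2J)$ represents an element of $S_J$, for each $J$.

If $A$ contained a non-trivial progression, the $2$-adic valuation of $y$ would lie in one of the ranges $[J,2J)$. Then $P_i(y) \equiv iy \pmod{2^{2J}}$, and the corresponding blocks would form a non-constant arithmetic progression in $S_J$. Hence $r_P(N) \ge \frac12(\rho/2)^nN$. A quasipolynomial bound for this one family would therefore imply a quasipolynomial bound for $(m+1)$-term arithmetic progressions.
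\end{example}

\subsection{From local to global}

For functions $f_0,\dots,f_m$ on $\Z/n\Z$, put
\begin{equation}\label{lambda-def}
\Lambda(f_0,\dots,f_m) \coloneqq \E_{x,y \in \Z/n\Z}\prod_{i=0}^m f_i(x+P_i(y)),
\end{equation}
and write $\Lambda(B)$ when every $f_i$ is $1_B$. The central result of the paper says that a progression-free set of integers gives rise to a set with very few progressions modulo $q^K$.

\begin{theorem}[Local-to-global principle]\label{ltg}
For each family $P$ of distinct degrees there is a constant $C$ with the following property. Let $L \ge C$ be an integer, let $e^{-L} \le \alpha \le 1$, and let $N \ge \exp(L^C)$. Suppose that $A \subset [N]$ has at least $\alpha N$ elements and contains no non-trivial progression with $y \le \exp(L^C)$. Then there are a squarefree $q \ge 2$, an integer $K \ge 1$, and a set $B \subset \Z/q^K\Z$ of density at least $(\alpha/2)^C$, such that
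$$ \Lambda(B) \le q^{-L^3}. $$
\end{theorem}

We prove this in Sections \ref{spread-sec} and \ref{ltg-sec}. It is complemented by the following lower bounds, proved in Section \ref{local-sec}. Their important feature is that they do not depend on $K$.

\begin{theorem}[Local supersaturation]\label{local}
Let $q \ge 2$ be squarefree, let $K \ge 1$, and let $B \subset \Z/q^K\Z$ have density $\beta>0$.
\begin{itemize}
\item[(i)] If $P$ is as in Theorem \ref{main-mono}, then $\Lambda(B) \ge q^{-O_P(\log^2(2/\beta))}$.
\item[(ii)] If $P$ is as in Theorem \ref{main-gen}, then $\Lambda(B) \ge q^{-O_{P,\eta}(\beta^{-\eta})}$ for every $\eta>0$.
\end{itemize}
\end{theorem}

\begin{proof}[Proof of Theorems \ref{main-mono} and \ref{main-gen}, assuming Theorems \ref{ltg} and \ref{local}]
Let $N$ be large and put $L \coloneqq \lfloor(\log N)^{1/C}\rfloor$. Suppose that $P$ consists of monomials and $r_P(N) \ge e^{-L}N$. Then the set $B$ from Theorem \ref{ltg} satisfies $q^{-O(L^2)} \le \Lambda(B) \le q^{-L^3}$, which is impossible for large $L$. This proves Theorem \ref{main-mono}.

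Now let $P$ be jointly intersective, fix $t>0$, and suppose that $r_P(N) \ge L^{-t}N$. Then $B$ has density at least $(2L^t)^{-C}$. Theorem \ref{local}(ii) with $\eta=1/(Ct)$ gives $\Lambda(B) \ge q^{-O_{P,t}(L)}$, which is again impossible for large $L$. Taking $t=Cs$ proves Theorem \ref{main-gen}.
\end{proof}

\begin{remark}
The same argument bounds the step of the progression. For monomials, any subset of $[N]$ of density $\alpha$ contains a non-trivial progression with $y \le \exp(C'\log^{C'}(2/\alpha))$, once $N$ exceeds this quantity; here $C'$ depends only on $P$. We do not obtain a power saving in $N$, and we do not treat repeated degrees or patterns in higher dimensions.
\end{remark}

\subsection{An application to sparse sets}

Theorem \ref{main-gen} gives the analogue, for these patterns, of Erd\H{o}s's conjecture on arithmetic progressions.

\begin{corollary}\label{erdos}
Let $P$ be a jointly intersective family of distinct degrees, and let $A$ be a set of positive integers. Suppose that $\sum_{a \in A}1/a=\infty$, or more generally that for some $s$ one has $|A \cap [N]| \ge N(\log N)^{-s}$ for infinitely many $N$. Then $A$ contains infinitely many non-trivial progressions.
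\end{corollary}

\begin{proof}
Otherwise we can delete finitely many elements to leave none. Theorem \ref{main-gen} then gives $|A \cap [N]| \ll_s N(\log N)^{-s}$ for every $s$, contradicting either hypothesis.
\end{proof}

Tao and Ziegler \cite{tz-primes} proved that subsets of the primes of positive relative density contain every polynomial progression with $P_i(0)=0$, by transference from a sieve majorant; see \cite{tz-patterns} for asymptotics. For distinct degrees, Corollary \ref{erdos} recovers their existence theorem from Chebyshev's lower bound alone. It also applies to subsets of the primes of relative density $(\log N)^{-s}$, and to sets that have no pseudorandom majorant.

\section{Sketch of the argument}\label{sketch-sec}

The one substantial analytic input is the multilinear Weyl inequality of Kosz, Mirek, Peluse, Wan and Wright \cite{kmpww}. Up to an error $R^{-\gamma}$, it says that a count of progressions depends only on frequencies near rationals of denominator at most $R$. For a set of density $\alpha$ one must take $R$ to be at least a power of $1/\alpha$. One cannot afford to make $y$ divisible by all the primes up to $R$.

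Instead we divide the primes into two groups. The first, with product $q$, consists of the primes up to a power of $L$, together with a few further primes at which $A$ is badly distributed. We choose $q$ so that, on many short progressions of difference $q^K$, the set $A$ is \emph{spread}: passing to a residue class modulo $r$, with $r$ coprime to $q$, raises its density by a factor of at most $r^\eps$.

Hypercontractivity shows that the part of a normalised spread function with denominators up to $T$ has size $O(T^{2\eps})$, with no loss in $\alpha$. The Weyl inequality, applied separately to each range of denominators, then shows that the primes outside $q$ reduce the count by a factor of at most two.

The terms of a progression live at different scales $y^{d_i}$, and it would be costly to make $A$ spread at each scale in turn. This is not needed. We arrange spreadness at the finest scale only, and since our estimate is multilinear it survives averaging to all coarser scales. Propositions \ref{overlap} and \ref{scale} then produce a single set of residues modulo $q^K$ that is popular at all these scales.

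\subsection*{Notation}
Implied constants may depend on $P$. We write $e(\theta) \coloneqq e^{2\pi i\theta}$, and $\den(\xi)$ for the denominator of $\xi \in \Q/\Z$. There are at most $T^2$ such $\xi$ with $\den(\xi) \le T$. A periodic function on $\Z$ is viewed as a function on $\Z/n\Z$ for any period $n$. Its \emph{frequencies} are the $\xi \in \Q/\Z$ appearing in its Fourier expansion, and its norms $\|\cdot\|_s$ are taken with respect to uniform probability measure. Neither these norms nor \eqref{lambda-def} depend on the choice of period. Norms for counting measure are written $\|\cdot\|_{\ell^s}$.

We will often use the following fact. If $f$ is $1$-bounded with period $r$, and $\CC$ is an arithmetic progression whose difference is coprime to $r$, then
\begin{equation}\label{equi}
|\E_{x \in \CC}f(x)-\E_{x \in \Z/r\Z}f(x)| \le 2r/|\CC|.
\end{equation}

\section{The multilinear Weyl inequality}\label{weyl-sec}

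Let $\mathfrak M(R,X)$ be the set of $\theta \in \R/\Z$ at distance at most $R/X$ from some $\xi$ with $\den(\xi) \le R$. The following is a special case of the multilinear Weyl inequality of \cite{kmpww}, which builds on \cite{pp,peluse,kmt}. It is through this theorem that concatenation enters our argument.

\begin{theorem}[Kosz--Mirek--Peluse--Wan--Wright]\label{weyl}
There is $0<\gamma \le 1$, depending only on $P$, such that the following holds. Let $1 \le R \le M$ and $F_1,\dots,F_m \in \ell^1(\Z^m)$. Suppose that for some $j$ the Fourier transform of $F_j$ in the $j$th variable vanishes on $\mathfrak M(R,M^{d_j})$. Then, with $\mathbf e_1,\dots,\mathbf e_m$ the standard basis,\footnote{The version with $y \in (M/2,M]$ is equivalent to this one by dyadic decomposition, after decreasing $\gamma$.}
$$ \Big\| \E_{y \in [M]}\prod_{i=1}^m F_i(\,\cdot+P_i(y)\mathbf e_i)\Big\|_{\ell^{(m+1)/m}} \ll R^{-\gamma}\prod_{i=1}^m\|F_i\|_{\ell^{m+1}}. $$
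\end{theorem}

We need two one-dimensional consequences. The uniformity in the $t_i$ in the second is the reason for quoting the theorem in $\Z^m$.

\begin{corollary}\label{weyl-cor}
Let $1 \le j \le m$ and $R \ge 1$.
\begin{itemize}
\item[(i)] If $M \ge R$, $f_0,\dots,f_m \in \ell^1(\Z)$, and the Fourier transform of $f_j$ vanishes on $\mathfrak M(R,M^{d_j})$, then
$$ \Big|\sum_{x \in \Z}\E_{y \in [M]}\prod_{i=0}^m f_i(x+P_i(y))\Big| \ll R^{-\gamma}\prod_{i=0}^m\|f_i\|_{\ell^{m+1}}. $$
\item[(ii)] If $f_0,\dots,f_m$ are functions on $\Z/n\Z$, $t_1,\dots,t_m$ are integers, and $\den(t_j\xi)>R$ for every frequency $\xi$ of $f_j$, then
$$ \Big|\E_{x,y \in \Z/n\Z}f_0(x)\prod_{i=1}^m f_i(x+t_iP_i(y))\Big| \ll R^{-\gamma}\prod_{i=0}^m\|f_i\|_{m+1}, $$
uniformly in $n$ and the $t_i$.
\end{itemize}
\end{corollary}

\begin{proof}
For (i), put $F_i(v) \coloneqq f_i(v_1+\dots+v_m)\prod_{l \ne j}1_{|v_l| \le H}$ for $0 \le i \le m$. Pair the average in Theorem \ref{weyl} with $F_0$, use H\"older's inequality, divide by $(2H+1)^{m-1}$, and let $H \to \infty$.

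For (ii), fix a non-negative, non-zero Schwartz function $\phi$ on $\R^m$ with compactly supported Fourier transform. For $x \in \Z/n\Z$ put
$$F_i(v) \coloneqq f_i(x+t_1v_1+\dots+t_mv_m)\phi(v/H).$$
If $M$ is large, the finitely many points $t_j\xi$ lie outside the closed set $\mathfrak M(R,M^{d_j})$, so Theorem \ref{weyl} applies once $H$ is large. Pair with $F_0$, average over $x$ using H\"older's inequality, and divide by $H^m\int\phi^{m+1}$. Letting $H \to \infty$ and then $M \to \infty$ gives the claim.
\end{proof}

\section{The local problem}\label{local-sec}

Here we prove Theorem \ref{local}. Lifting $B$ to a larger modulus changes neither $\beta$ nor $\Lambda(B)$, so we may take $K$ as large as we like.

\subsection{Monomials}

Let $J \coloneqq \lceil C_1\log(2/\beta)\rceil$ for a large constant $C_1$, and let $u \coloneqq q^J$. Let $F_{i,k}$ be the conditional expectation of $1_B$ on the residue classes modulo $u^{kd_i}$. By Proposition \ref{scale} there is $k \ll \log(2/\beta)$ with
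\begin{equation}\label{close}
\|F_{i,k+1}-F_{i,k}\|_1 \le \beta/(16m) \qquad (1 \le i \le m).
\end{equation}
Put $t_i \coloneqq u^{kd_i}$, so that $P_i(u^ky)=t_iP_i(y)$. Restricting $y$ to multiples of $u^k$ in \eqref{lambda-def} gives
$$ u^k\Lambda(B) \ge \E_{x,y}1_B(x)\prod_{i=1}^m1_B(x+t_iP_i(y)). $$

Let $\xi$ be a frequency of $1_B-F_{i,k+1}$. Then $u^{d_i}t_i\xi \ne 0$. So $\den(t_i\xi)$ divides $q^K$ but not $q^J$, and therefore exceeds $2^J$. Applying Corollary \ref{weyl-cor}(ii) once for each $i$, we obtain
$$ u^k\Lambda(B) \ge \E_{x,y}1_B(x)\prod_{i=1}^mF_{i,k+1}(x+t_iP_i(y))-O(2^{-\gamma J}). $$

Fix $y$. The function $F_{i,k}$ is invariant under translation by $t_iP_i(y)$. By \eqref{close}, this translation therefore changes $F_{i,k+1}$ by at most $\beta/(8m)$ in $L^1$, and it preserves periodicity modulo $u^{(k+1)d_i}$. Proposition \ref{overlap} shows that the average over $x$ is at least $\frac\beta2(\beta/(8m))^m$. If $C_1$ is large enough, we conclude that $\Lambda(B) \gg \beta^{m+1}q^{-Jk}$. This proves Theorem \ref{local}(i).

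\subsection{General families}

Without homogeneity, the Weyl inequality deteriorates when $y$ is confined to a residue class, and the exponents of our moduli have to grow geometrically. We compensate by gaining an arbitrarily large constant factor at each step. For this we use a form of the Bergelson--Leibman theorem that is uniform in the coefficients. As in \cite{tz-primes}, the uniformity comes from the multidimensional theorem.

\begin{lemma}[Uniform recurrence]\label{unif}
Let $f \colon \Z/n\Z \to [0,1]$ have mean at least $\delta>0$. Let $U_1,\dots,U_m \in \Z[y]$ have degree at most $d$ and vanish at the origin. Then
$$ \E_{x,y \in \Z/n\Z}f(x)\prod_{i=1}^mf(x+U_i(y)) \gg_{\delta,m,d} 1. $$
\end{lemma}

\begin{proof}
By \cite{bl} there is $n_0=n_0(\delta,m,d)$ such that every subset of $[n_0]^{md}$ of density at least $\delta/4$ contains points $v$ and $v+\sum_{s=1}^dt^s\mathbf e_{i,s}$ $(1 \le i \le m)$, for some $1 \le |t| \le n_0$.

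Write $U_i(y)=\sum_sc_{i,s}y^s$. The set $S \coloneqq \{f \ge \delta/2\}$ has density at least $\delta/2$. Fix $y$. For a proportion at least $\delta/4$ of the $x$, the set of $v \in [n_0]^{md}$ with $x+\sum_{i,s}v_{i,s}c_{i,s}y^s \in S$ has density at least $\delta/4$. Pigeonholing in $(v,t)$ and translating $x$, we find $1 \le |t| \le n_0$ with
$$ \E_x1_S(x)\prod_{i=1}^m1_S(x+U_i(ty)) \gg_{\delta,m,d} 1. $$
Each map $y \mapsto ty$ is at most $n_0$-to-one on $\Z/n\Z$. So the values $ty$ obtained in this way make up a proportion at least $1/(2n_0^2)$ of the group, and the lemma follows.
\end{proof}

\begin{lemma}[Smoothing inside residue classes]\label{smooth}
There is an integer $D \ge 2$, depending only on $P$, such that the following holds whenever $j \ge D$ and $Dj \le K$. Let $X,Y \subset \Z/q^K\Z$ be residue classes modulo $q^j$, and let $F$ be the conditional expectation of $1_B$ on the classes modulo $q^{Dj}$. Then
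$$ \E_{x \in X,y \in Y}\prod_{i=0}^m1_B(x+P_i(y)) = \E_{x \in X,y \in Y}\prod_{i=0}^mF(x+P_i(y))+O(2^{-j}). $$
\end{lemma}

\begin{proof}
Identify $\Z/q^K\Z$ with $\prod_{p|q}\Z/p^K\Z$. Let $\Pi_p$ be the operator that averages the $p$-coordinate over its class modulo $p^{Dj}$. We claim that if $f_0,\dots,f_m$ are $1$-bounded and $\Pi_pf_l=0$ for some $l \ge 1$, then
\begin{equation}\label{one-place}
\E_{x \in X,y \in Y}\prod_{i=0}^mf_i(x+P_i(y)) \ll p^{-2j}.
\end{equation}
Freezing the other coordinates of $x$ and $y$, we may assume that $q=p$. We may also assume that $P_1(y)=by+b'$ is linear, since otherwise we can adjoin the polynomial $y$ to the family, together with the function $1$.

Let $p^v$ be the exact power of $p$ dividing $b$. If $D$ is large, then $j+v \le Dj$. Split $X$ into $p^v=O(1)$ classes $a$ modulo $p^{j+v}$, and pick $z \in Y$. For $x$ in the class $a$, the condition $y \in Y$ is equivalent to
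$$x+P_1(y) \equiv a+P_1(z) \pmod{p^{j+v}}.$$
Both restrictions can thus be absorbed into $f_0$ and $f_1$ by multiplying by indicators of classes modulo $p^{j+v}$. Such multiplications commute with $\Pi_p$, so all frequencies of the $l$th function still have denominator greater than $p^{Dj}$. Corollary \ref{weyl-cor}(ii) now bounds the left side of \eqref{one-place} by $O(p^{2j-\gamma'Dj})$, where $\gamma'$ is the exponent for the possibly enlarged family. This proves \eqref{one-place} if $D \ge 4/\gamma'$.

We have $F=(\prod_{p|q}\Pi_p)1_B$. Inserting the operators $\Pi_p$ one at a time, we can replace $1_B$ by $F$ in positions $1,\dots,m$ with total error $O(\sum_pp^{-2j})=O(2^{-j})$. The replacement in position $0$ is then exact, since $X$ and all the other factors are invariant under $x \mapsto x+q^{Dj}$.
\end{proof}

We now prove Theorem \ref{local}(ii). Put $\Theta \coloneqq D^{2/\eta}$ and $J \coloneqq \lceil C_2\log(2/\beta)\rceil$, where $C_2$ is large in terms of $P$ and $\eta$. Let $\sigma_k$ be the largest density of $B$ in a residue class modulo $q^{D^kJ}$. Since $\beta \le \sigma_k \le 1$, there is $0 \le k \le \log(2/\beta)/\log\Theta$ with $\sigma_{k+1} \le \Theta\sigma_k$. Put $j \coloneqq D^kJ$, so that
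$$ j \le (2/\beta)^{\eta/2}J \ll_\eta \beta^{-\eta}. $$

Let $X$ be a class modulo $q^j$ in which $B$ has density $\sigma_k$. Let $z$ be a common root of the $P_i$ modulo $q^K$, and let $Y$ be its class modulo $q^j$. Then
$$P_i(z+q^jy) \equiv q^jU_i(y) \pmod{q^K},$$
where $U_i(y) \coloneqq q^{-j}(P_i(z+q^jy)-P_i(z))$ has integer coefficients and vanishes at the origin.

With $F$ as in Lemma \ref{smooth}, the function $F/\sigma_{k+1}$ takes values in $[0,1]$ and has mean at least $1/\Theta$ on $X$. Identifying $X$ with $\Z/q^{K-j}\Z$ and applying Lemma \ref{unif}, we get
$$ \E_{x \in X,y \in Y}\prod_{i=0}^mF(x+P_i(y)) \gg_\eta \beta^{m+1}. $$
The implied constant does not depend on $C_2$. So for $C_2$ large this dominates the error in Lemma \ref{smooth}, and $\Lambda(B) \gg_\eta \beta^{m+1}q^{-2j}$. The proof of Theorem \ref{local} is complete.

\section{Spread functions}\label{spread-sec}

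\subsection{A hypercontractive inequality}

Consider a finite product of finite probability spaces, with coordinates $x_p$. Let $\E_p$ denote averaging in $x_p$. For a set $S$ of coordinates put $\Delta_S \coloneqq \prod_{p \in S}(1-\E_p)$. Every function has an orthogonal decomposition $G=\sum_SG_S$, where $G_S \coloneqq \Delta_S\prod_{p \notin S}\E_pG$. We say that $G$ has \emph{degree at most $\nu$} if $G_S=0$ for $|S|>\nu$. Define
$$ N_S(G)(x_S) \coloneqq \big(\E_{x_{S^c}}|\Delta_SG(x_S,x_{S^c})|^2\big)^{1/2}. $$

The following is a crude form of the hypercontractive inequality for global functions of Keevash, Lifshitz, Long and Minzer \cite{kllm}; see \cite{klm} for a sharp form. We include a proof.

\begin{lemma}\label{hyper}
If $G$ has degree at most $\nu$ and $\ell \ge 2$ is even, then
$$\|G\|_\ell \le (2\ell)^\nu\max_{S,x_S}N_S(G)(x_S).$$
\end{lemma}

\begin{proof}
Let $\mathcal T$ be the operator that multiplies $G_S$ by $\ell^{-|S|}$. We first show that
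\begin{equation}\label{tensor}
\E|\mathcal TG|^\ell \le \sum_S\E N_S(G)^\ell
\end{equation}
for functions $G$ with values in any Hilbert space, whose norm we denote by $|\cdot|$.

Suppose that there is one coordinate, and write $G=a+Z$ with $a$ constant and $\E Z=0$. Expand $(|a|^2+2\operatorname{Re}\langle a,Z/\ell\rangle+|Z/\ell|^2)^{\ell/2}$. The term linear in $Z$ has mean zero. Bounding the other terms by Cauchy--Schwarz gives
$$ \E|a+Z/\ell|^\ell \le |a|^\ell+\sum_{k=2}^\ell\binom\ell k\ell^{-k}|a|^{\ell-k}\E|Z|^k. $$
We have $|a|^{\ell-k}|Z|^k \le |a|^{\ell-2}|Z|^2+|Z|^\ell$ and $\sum_{k \ge 2}1/k!<1$. So the right side is at most $(|a|^2+\E|Z|^2)^{\ell/2}+\E|Z|^\ell$, which is \eqref{tensor}.

In general, let $p$ be one coordinate, let $x'$ denote the others, and let $\mathcal T'$ be the operator acting in $x'$. The one-coordinate case gives
$$ \E|\mathcal TG|^\ell \le \E_{x'}\big(\E_{x_p}|\mathcal T'G|^2\big)^{\ell/2}+\E_{x_p}\E_{x'}|\mathcal T'\Delta_{\{p\}}G|^\ell. $$
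Apply the induction hypothesis to both terms, regarding $G$ in the first as a function of $x'$ with values in a space of square-integrable functions of $x_p$. We get the terms of \eqref{tensor} with $p \notin S$ and with $p \in S$ respectively.

For fixed $x_S$, the functions $G_{S'}$ with $S' \supset S$ are orthogonal in $x_{S^c}$, and their sum is $\Delta_SG$. Hence $N_S(\mathcal T^{-1}G) \le \ell^\nu N_S(G)$ and $\sum_S\E N_S(G)^2 \le 2^\nu\|G\|_2^2=2^\nu N_\emptyset(G)^2$. Applying \eqref{tensor} to $\mathcal T^{-1}G$ gives $\|G\|_\ell^\ell \le \ell^{\nu\ell}2^\nu\max N_S(G)^\ell$.
\end{proof}

\subsection{Periodic models}

From now on we fix $\eps \coloneqq 1/\lceil16m/\gamma\rceil$. For the rest of this section, $\ell \ge m+1$ is an even integer, $w \coloneqq (8\ell)^{2/\eps}$, $R \ge w$, and $q$ is an integer divisible by every prime up to $w$. Let $\Xi(T)$ be the set of $\xi \in \Q/\Z$ whose denominator is at most $T$ and coprime to $q$. Note that $\Xi(w)=\{0\}$.

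\begin{definition}[Spread functions]\label{spread-def}
Let $\CC$ be an arithmetic progression with at least $4R^{m(2\ell+1)}$ terms, whose difference is a power of $q$. A function $g \colon \CC \to [0,e^\ell]$ is \emph{spread} if it has mean $1$ and
$$ \E_{x \in \CC \cap (a+r\Z)}g(x) \le r^\eps $$
for all $a \in \Z$ and all $r \le R^m$ coprime to $q$. Its \emph{periodic model} at level $T$ is the real-valued function on $\Z$ given by
$$ g^{\le T}(x) \coloneqq \sum_{\xi \in \Xi(T)}\hat g(\xi)e(\xi x), \qquad \hat g(\xi) \coloneqq \E_{x \in \CC}g(x)e(-\xi x). $$
\end{definition}

The next proposition is a high-moment relative of the arithmetic level-$d$ inequality of Green and Sawhney \cite{gs}.

\begin{proposition}[Size of the model]\label{size}
If $g$ is spread and $1 \le T \le R^m$, then $\|g^{\le T}\|_\ell \le 11T^{2\eps}$.
\end{proposition}

\begin{proof}
Let $\nu \coloneqq \lfloor\log T/\log w\rfloor$. An integer up to $T$ that is coprime to $q$ has at most $\nu$ prime factors, counted with multiplicity.

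We treat all restrictions of $g$ to residue classes together. For $r \le T$ coprime to $q$, let $\Xi_r$ be the set of $\xi \in \Xi(T/r)$ with denominator coprime to $r$. For $a \in \Z$ put
$$ \hat g_{r,a}(\xi) \coloneqq r\,\E_{x \in \CC}g(x)1_{x \equiv a\,(r)}e(-\xi x), \qquad G_{r,a}(x) \coloneqq \sum_{\xi \in \Xi_r}\hat g_{r,a}(\xi)e(\xi x). $$
Let $\Gamma$ be the largest of the norms $\|G_{r,a}\|_2$. We claim that, for all $r$ and $a$,
\begin{equation}\label{self}
\|G_{r,a}\|_\ell \le (8\ell)^\nu\Gamma.
\end{equation}

By the Chinese remainder theorem, $G_{r,a}$ is a function of degree at most $\nu$ on the product of the spaces $\Z/p^\nu\Z$, over the primes $p \le T$ not dividing $qr$. Fix a set $S$ of these primes, and fix the coordinates in $S$ to be those of an integer $b$. The operator $\Delta_S$ retains the frequencies whose denominator is divisible by every prime in $S$. Each of these is uniquely a sum $\zeta+\xi$, where $r_1=\den(\zeta)$ has set of prime factors exactly $S$ and $\xi \in \Xi_{rr_1}$. M\"obius inversion gives
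$$ \sum_{\den(\zeta)=r_1}\hat g_{r,a}(\zeta+\xi)e(\zeta b) = \sum_{r_2|r_1}\mu(r_1/r_2)\hat g_{rr_2,a'}(\xi), $$
where $a' \equiv a \pmod r$ and $a' \equiv b \pmod{r_2}$.

Since $\Xi_{rr_1} \subset \Xi_{rr_2}$, each pair $(r_1,r_2)$ contributes a function of the remaining coordinates with $L^2$ norm at most $\Gamma$. There are at most $\binom\nu{|S|} \le 2^\nu$ choices of $r_1$, and for each at most $2^\nu$ choices of $r_2$ with $\mu(r_1/r_2) \ne 0$. So $N_S(G_{r,a}) \le 4^\nu\Gamma$, and \eqref{self} follows from Lemma \ref{hyper}.

Now choose $r,a$ so that $G \coloneqq G_{r,a}$ has $\|G\|_2=\Gamma$. Let $\CC' \coloneqq \CC \cap (a+r\Z)$. Then $2T^{2\ell} \le |\CC'| \le 2|\CC|/r$. By H\"older's inequality,
$$ \Gamma^2 = r\,\E_{x \in \CC}g(x)1_{\CC'}(x)\overline{G(x)} \le 2\big(\E_{\CC'}g\big)^{1-1/\ell}\|g\|_\infty^{1/\ell}\big(\E_{\CC'}|G|^\ell\big)^{1/\ell} \le 2eT^\eps\big(\E_{\CC'}|G|^\ell\big)^{1/\ell}. $$
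The Fourier coefficients of $|G|^\ell$ have absolute sum at most $(T\Gamma)^\ell$. Its frequencies have denominators at most $T^\ell$ and coprime to the difference of $\CC'$. So \eqref{equi} and \eqref{self} give
$$ \E_{\CC'}|G|^\ell \le \|G\|_\ell^\ell+\Gamma^\ell \le \big(2(8\ell)^\nu\Gamma\big)^\ell. $$
Hence $\Gamma \le 4eT^\eps(8\ell)^\nu$. Finally $g^{\le T}=G_{1,0}$ and $(8\ell)^{2\nu}=w^{\eps\nu} \le T^\eps$, so the proposition follows from \eqref{self}.
\end{proof}

\begin{proposition}[The primes outside $q$ are harmless]\label{harmless}
Let $g_0,\dots,g_m$ be spread functions, possibly on different progressions. Then
$$ \Lambda(g_0^{\le R^m},g_1^{\le R},\dots,g_m^{\le R})=1+O(w^{-\gamma/2}). $$
\end{proposition}

\begin{proof}
For $T \le R$ let $\lambda(T) \coloneqq \Lambda(g_0^{\le R^m},g_1^{\le T},\dots,g_m^{\le T})$. Since $g_i^{\le w}=1$, we have $\lambda(w)=1$.

Let $T<T' \le \min(T^2,R)$. Then $\lambda(T')-\lambda(T)$ telescopes into $m$ terms. In the $j$th, position $j$ holds $g_j^{\le T'}-g_j^{\le T}$, all of whose frequencies have denominator greater than $T$. The functions in positions $1,\dots,m$ have frequencies in $\Xi(T')$, so only the frequencies in $\Xi((T')^m)$ matter in position $0$. We may thus replace the function there by $g_0^{\le(T')^m}$. Corollary \ref{weyl-cor}(ii) and Proposition \ref{size} give
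$$ \lambda(T')-\lambda(T) \ll T^{-\gamma}(T')^{4m\eps} \le T^{-\gamma+8m\eps} \le T^{-\gamma/2}. $$
Sum this along the sequence $w,w^2,w^4,\dots$, stopped at $R$.
\end{proof}

\section{Proof of Theorem \ref{ltg}}\label{ltg-sec}

Let $L$ be large in terms of $P$, and set
$$ \ell \coloneqq 2L, \qquad w \coloneqq (8\ell)^{2/\eps}, \qquad K \coloneqq wL^4, \qquad R \coloneqq 2^K, \qquad V \coloneqq 2^{w^2L^5}. $$
Take $C$ so large that $V^{4d(d+L^2)} \le \exp(L^C)$. Increasing $N$ by a factor of at most two, we may assume that $N$ is a multiple of $V^{4d(d+L^2)}$. The set $A$ now has density at least $\alpha_0 \coloneqq \alpha/2$. For a positive integer $H$, let $\I(H)$ be the partition of $\Z$ into the intervals $(nH,(n+1)H]$.

\subsection{Choosing the modulus}

Let $W \le 4^w$ be the product of the primes up to $w$, and let $\tau \coloneqq 4/\eps$. For each squarefree $n$ coprime to $W$, partition $[N]$ into the sets $J \cap (a+(Wn)^K\Z)$ with $J \in \I(V)$, and let $f_n$ be the conditional expectation of $1_A$ on this partition. Choose $n$ to maximise
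$$ n^{-1}\,\E_{[N]}f_n^\tau. $$
This quantity is at most $1/n$, and it is at least $\alpha_0^\tau$ when $n=1$. So the maximum exists, and $n \le \alpha_0^{-\tau}$. Put $q \coloneqq Wn$ and $Q \coloneqq q^K$. Then
\begin{equation}\label{sizes}
q \le e^{2w} \qquad\text{and}\qquad QR^L=V^{o(1)} \quad\text{as } L \to \infty.
\end{equation}

We call the sets $\CC(J,a) \coloneqq J \cap (a+Q\Z)$, for $J \in \I(V)$ and $a \in \Z/Q\Z$, \emph{cells}. Each has $V/Q+O(1)$ elements, so
\begin{equation}\label{cell-avg}
\E_{x \in J}f(x)=\E_{a \in \Z/Q\Z}\E_{x \in \CC(J,a)}f(x)+O(\|f\|_\infty Q/V)
\end{equation}
for any function $f$.

Let $1<r \le R$ be coprime to $q$, and let $r'$ be the product of the primes dividing $r$. Call a cell $\CC \subset [N]$ \emph{$r$-concentrated} if the density of $A$ on some set $\CC \cap (b+r\Z)$ exceeds $r^\eps f_n(\CC)$. Such a set occupies a proportion at least $1/(2r)$ of $\CC$. As $r$ divides $(r')^K$, it is a union of atoms of the partition defining $f_{nr'}$. So on an $r$-concentrated cell, Jensen's inequality gives
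$$ \E_\CC f_{nr'}^\tau \ge \tfrac12r^3f_n(\CC)^\tau. $$
On the other hand $\E f_{nr'}^\tau \le r\,\E f_n^\tau$, by maximality. The $r$-concentrated cells therefore account for a proportion at most $2/r^2$ of $\E f_n^\tau$. Since $r>w$, these proportions sum to at most $1/4$. The cells with $f_n<\alpha_0/2$ account for at most a further $1/4$, because $\E f_n^\tau \ge \alpha_0^\tau$.

Call the remaining cells in $[N]$ \emph{good}. They cover a proportion at least $\alpha_0^\tau/2$ of $[N]$. Define $g \coloneqq 1_A/f_n$ on the good cells and $g \coloneqq 0$ elsewhere on $\Z$, and let $g_{J,a}$ be the restriction of $g$ to $\CC(J,a)$. Then
\begin{equation}\label{g-bound}
0 \le g \le 2/\alpha_0 \le \min(e^\ell,R^\eps).
\end{equation}
On each good cell, $g_{J,a}$ is spread. Indeed the cell is long enough by \eqref{sizes}, the condition for $r \le R$ holds by construction, and the condition for $r>R$ follows from \eqref{g-bound}. On the other cells the periodic models of $g_{J,a}$ are zero. In all cases $|\hat g_{J,a}| \le 1$.

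Let $\Omega \subset [N]\times\Z/Q\Z$ be the union of the sets $J\times\{a\}$ for which $\CC(J,a)$ is good. Its density $\beta$ satisfies
\begin{equation}\label{beta}
\beta \ge \alpha_0^\tau/4 \ge e^{-O(L)}.
\end{equation}

\subsection{Choosing the scale}

For $1 \le i \le m$ and $d \le k \le d+L^2$, put $H_{i,k} \coloneqq V^{d_i(4k-2)}$; these numbers divide $N$. For $(x,a) \in \Z\times\Z/Q\Z$, let $F_{i,k}(x,a)$ be the average of $1_\Omega(\cdot,a)$ over the interval of $\I(H_{i,k})$ containing $x$. In this subsection, norms are taken on $[N]\times\Z/Q\Z$ with uniform probability measure. By Proposition \ref{scale} and \eqref{beta}, there is $d \le k<d+L^2$ with
$$ \|F_{i,k+1}-F_{i,k}\|_1 \ll \beta L^{-1/2} \qquad (1 \le i \le m). $$
Fix this $k$ and put $M \coloneqq V^{4k}$, $H_i \coloneqq H_{i,k}$, $F_i \coloneqq F_{i,k}$ and $F_0 \coloneqq 1_\Omega$. Thus
$$V^{4d} \le M \le \exp(L^C), \qquad H_i=M^{d_i}V^{-2d_i}, \qquad H_{i,k+1}=M^{d_i}V^{2d_i}.$$

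A shift of $x$ by $h=O(M^{d_i})$ changes $F_{i,k+1}$ by $O(V^{-2})$ in $L^1$. It therefore changes $F_i$ by $O(\beta L^{-1/2})$. Given $y \in [M]$, let $h_i$ be the multiple of $H_i$ with $h_i \le P_i(y)<h_i+H_i$, and put
$$ F_i'(x,a) \coloneqq \min\big(F_i(x+h_i,a),F_i(x+h_i+H_i,a)\big). $$
This function is constant in $x$ on the intervals of $\I(H_i)$, it is at most $F_i(x+P_i(y),a)$, and $\|F_i-F_i'\|_1 \le \beta/(8m)$. Define
\begin{equation}\label{bxy}
B_{x,y} \coloneqq \Big\{a \in \Z/Q\Z : (x,a) \in \Omega \text{ and } F_i(x+P_i(y),a) \ge \frac\beta{8m} \text{ for } 1 \le i \le m\Big\}.
\end{equation}
By Proposition \ref{overlap}, the density of $B_{x,y}$ has average at least $\beta/2$ over $x \in [N]$, for each $y$. Hence
\begin{equation}\label{many}
|B_{x,y}| \ge \beta Q/4 \quad\text{for a proportion at least $\beta/4$ of the pairs } (x,y) \in [N]\times[M].
\end{equation}
One of these sets will be the set $B$ of the theorem.

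\subsection{Passing to periodic models}

For functions on $\Z$ write
$$ \Lambda_M(u_0,\dots,u_m) \coloneqq \frac1N\sum_{x \in \Z}\E_{y \in [M]}\prod_{i=0}^mu_i(x+P_i(y)). $$
The values $P_0(y),\dots,P_m(y)$ are distinct for all but $O(1)$ values of $y$. Since $g$ is supported on $A$, the hypothesis on $A$ and \eqref{g-bound} give
\begin{equation}\label{few}
\Lambda_M(g,\dots,g) \ll V^{-1}.
\end{equation}

For $1 \le i \le m$, $I \in \I(H_i)$ and $a \in \Z/Q\Z$, define the periodic function
\begin{equation}\label{GIa}
G_{I,a} \coloneqq \E_{J \in \I(V),\,J \subset I}\ g_{J,a}^{\le R}.
\end{equation}
Let $\tilde g_i(x) \coloneqq G_{I,a}(x)$, where $I \in \I(H_i)$ contains $x$ and $a$ is the class of $x$. This function is supported on $[N]$ and bounded by $R^2$. By Proposition \ref{size}, $\|G_{I,a}\|_\ell \le 11R^{2\eps}$. By \eqref{equi}, the mean of $|G_{I,a}|^\ell$ on any cell is $\|G_{I,a}\|_\ell^\ell+O(R^{3\ell}Q/V)$. With \eqref{sizes} and \eqref{g-bound}, this gives
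\begin{equation}\label{norms}
\|g\|_{\ell^{m+1}},\ \|\tilde g_i\|_{\ell^{m+1}} \ll R^{2\eps}N^{1/(m+1)}.
\end{equation}

\begin{lemma}\label{replace}
We have $\Lambda_M(g,\tilde g_1,\dots,\tilde g_m)=\Lambda_M(g,\dots,g)+O(R^{-\gamma/2})$.
\end{lemma}

\begin{proof}
Fix $1 \le j \le m$ and let $h \coloneqq g-\tilde g_j$. We first show that
\begin{equation}\label{orth}
\E_{x \in I}h(x)e(-\theta x) \ll V^{-1/2} \qquad\text{for } I \in \I(H_j) \text{ and } \den(\theta) \le R.
\end{equation}
Since $R=2^K$, we can write $\theta=\theta_1+\xi$ with $Q\theta_1=0$ and $\xi \in \Xi(R)$. The factor $e(-\theta_1x)$ is constant on cells. The mean of $g(x)e(-\xi x)$ on $\CC(J,a)$ is $\hat g_{J,a}(\xi)$. By \eqref{equi}, the mean of $\tilde g_j(x)e(-\xi x)$ there is $\E_{J' \subset I}\,\hat g_{J',a}(\xi)+O(R^4Q/V)$. The main terms agree after averaging over $J \subset I$, so \eqref{orth} follows from \eqref{cell-avg} and \eqref{sizes}.

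Fix a Schwartz function $\phi$ on $\R$ whose Fourier transform equals $1$ on $[-1,1]$ and vanishes outside $[-2,2]$. Let $Z \coloneqq M^{d_j}/R$ and
$$ \psi(x) \coloneqq Z^{-1}\phi(x/Z)\sum_{\den(\theta) \le R}e(\theta x). $$
The fractions $\theta$ are $R^{-2}$-separated and $Z>4R^2$. So, by Poisson summation, the Fourier transform of $\psi$ on $\Z$ equals $1$ on $\mathfrak M(R,M^{d_j})$.

To estimate $h*\psi(x)=\sum_vh(v)\psi(x-v)$, split the sum into intervals $I \in \I(H_j)$. On each, replace $\phi((x-v)/Z)$ by its value at one point of $I$ and use \eqref{orth}. As $H_j/Z \le RV^{-2}$ and $|h| \ll R^2$, we get
$$ |h*\psi(x)| \ll R^2\big(V^{-1/2}+R^3V^{-2}\big)\,Z^{-1}\sum_{v \in [N]}\Big(1+\frac{|x-v|}Z\Big)^{-2}. $$
By Young's inequality, $\|h*\psi\|_{\ell^{m+1}} \ll V^{-1/3}N^{1/(m+1)}$.

The difference in the lemma telescopes into $m$ terms, the $j$th having $h$ in position $j$. Write $h=(h-h*\psi)+h*\psi$. We apply Corollary \ref{weyl-cor}(i) to the first part and H\"older's inequality to the second. By \eqref{norms}, the term is
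$$ O\big((R^{-\gamma}+V^{-1/3})R^{2\eps(m+1)}\big)=O(R^{-\gamma/2}). \qedhere $$
\end{proof}

\subsection{Counting in the model}

\begin{lemma}\label{count}
We have
$$ \Lambda_M(g,\tilde g_1,\dots,\tilde g_m) \ge \frac12\,\E_{x \in [N],\,y \in [M]}\,\E_{a,b \in \Z/Q\Z}\prod_{i=0}^mF_i\big(x+P_i(y),a+P_i(b)\big)-O(V^{-1/2}). $$
\end{lemma}

\begin{proof}
Split $[N]\times[M]$ into blocks $J\times Y$ with $J,Y \in \I(V)$. Call a block \emph{regular} if, for every $i \ge 1$, the set $J+P_i(Y)$ lies in a single interval $I_i \in \I(H_i)$. This set has diameter $O(VM^{d_i-1})$, which is $O(H_i/V)$ since $M \ge V^{4d}$. So for each $Y$, all but a proportion $O(1/V)$ of the $J$ give regular blocks. The other blocks contribute $O(R^{2m+1}/V)$ to each side.

Fix a regular block and $a,b \in \Z/Q\Z$, and put $G_i \coloneqq G_{I_i,a+P_i(b)}$. For $x \in \CC(J,a)$ and $y \in \CC(Y,b)$ we have $\tilde g_i(x+P_i(y))=G_i(x+P_i(y))$. Expanding each $G_i$ into its Fourier series, we see that the average of $g(x)\prod_{i \ge 1}\tilde g_i(x+P_i(y))$ over these $x,y$ equals
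$$ \sum_{\xi_1,\dots,\xi_m \in \Xi(R)}\hat g_{J,a}(-\xi_1-\dots-\xi_m)\prod_{i=1}^m\hat G_i(\xi_i)\ \E_{y \in \CC(Y,b)}e\Big(\sum_{i=1}^m\xi_iP_i(y)\Big). $$
The exponential has a period that is at most $R^m$ and coprime to $q$. By \eqref{equi}, we may replace its average by the average over a full period. The expression becomes
$$ \Lambda(g_{J,a}^{\le R^m},G_1,\dots,G_m)+O(R^{3m}Q/V). $$

Now insert \eqref{GIa} and expand by multilinearity. We obtain an average over $(m+1)$-tuples of cells. A tuple contributes zero unless all its cells are good, and otherwise it contributes at least $1/2$, by Proposition \ref{harmless}. For any $(x,y) \in J\times Y$, the proportion of tuples with all cells good is exactly $\prod_{i=0}^mF_i(x+P_i(y),a+P_i(b))$. Averaging over $a,b$ by means of \eqref{cell-avg}, and then over the blocks, proves the lemma; all the errors are $O(V^{-1/2})$ by \eqref{sizes}.
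\end{proof}

We can now finish the proof. If $a+P_i(b) \in B_{x,y}$ for all $0 \le i \le m$, then by \eqref{bxy} the product in Lemma \ref{count} is at least $(\beta/(8m))^m$. Combining Lemmas \ref{replace} and \ref{count} with \eqref{few}, we obtain
$$ \beta^m\,\E_{x \in [N],\,y \in [M]}\Lambda(B_{x,y}) \ll R^{-\gamma/2}. $$
By \eqref{many}, there is a pair $(x,y)$ such that $B \coloneqq B_{x,y}$ has density at least $\beta/4$ and $\Lambda(B) \ll \beta^{-m-1}R^{-\gamma/2}$. By \eqref{beta}, the density of $B$ is at least $(\alpha/2)^{\tau+4}$. By \eqref{beta} and \eqref{sizes}, for large $L$ we have
$$ \Lambda(B) \le e^{O(L)}2^{-\gamma wL^4/2} \le e^{-2wL^3} \le q^{-L^3}. $$
This proves Theorem \ref{ltg}, and with it Theorems \ref{main-mono} and \ref{main-gen}.

\end{document}
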